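\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title[Integer and real solutions to the Hurwitz problem]
{Integer and real solutions to the Hurwitz problem on compositions of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hurwitz problem has different answers over the integers and over the real numbers. For every $k$ there are sums of squares formulas of size $[r,s,N]$ with rational coefficients such that every integer formula with the same $r$ and $s$ needs more than $N+r^k$ squares. The rational formulas come from error-detecting subspaces of an exterior algebra. The obstruction is a lower bound for arbitrary integer formulas near the Hurwitz-Radon triples. It also proves that infinitely many triples of Lenzhen, Morier-Genoud and Ovsienko and of Hu, Huang and Zhang have the least possible third entry over the integers.
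\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A triple of positive integers $[r,s,N]$ is \emph{admissible} over a commutative ring $R$ if there is an identity
\[ (x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_N^2 \]
in which the $z_k$ are bilinear forms in $x$ and $y$ with coefficients in $R$. We write $r*_Rs$ for the least such $N$. The problem of finding these numbers was posed by Hurwitz \cite{H} in 1898, and its history is told in \cite{S}. The case $s=N$ was solved by Hurwitz \cite{H1} and Radon \cite{Rad}: over $\Z$, $\Q$ and $\R$ alike, $[r,N,N]$ is admissible exactly when $r\le\rho(N)$. Here $\rho(N)=8i+2^j$ if $N$ is an odd multiple of $2^{4i+j}$ with $0\le j\le 3$. Equivalently, $N$ must be a multiple of a certain power of two, denoted by $\delta(r)$.

Much of the later work has approached the real problem from two sides. Lower bounds for $r*_\R s$ have come from topology, and upper bounds from formulas with coefficients $0,\pm1$. Yuzvinsky \cite{Y1,Y2} described the latter by signed intercalate matrices and constructed them in twisted group algebras over $\Z_2^n$. His method was developed by Lam and Smith \cite{LS}, by Lenzhen, Morier-Genoud and Ovsienko \cite{LMGO}, and by Hu, Huang and Zhang \cite{HHZ}. The last two papers obtain infinite families by deleting variables and squares from a Hurwitz-Radon identity, and \cite{HHZ} leaves open whether its new triples are optimal.

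Behind this approach lies an old question: is anything lost by using integer coefficients? In other words, does $r*_\Z s=r*_\R s$ always hold? Equality is known when $r\le 9$, see \cite{S}. Shapiro conjectured that admissibility is the same over all fields of characteristic not $2$ \cite[Conjecture 14.22]{S}. Zhang and Zhu \cite{ZZ} recently refuted this with a formula of size $[12,12,18]$ over $\Q(\sqrt{-1})$ which has no real counterpart. Their example does not compare $\Z$ with $\R$. Neither do the asymptotic estimates of \cite{HWY} over $\Z$ and of \cite{Hr} over $\bbC$. To our knowledge, no triple has been shown to be admissible over $\R$ but not over $\Z$.

In the present paper we answer the question in the negative. We prove (Theorem \ref{thm:gap}) that for every $k$, and for all $r$ divisible by a suitable integer depending on $k$, there is an $s$ with
\begin{equation}\label{eq:main}
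r*_\Z s\;>\;(r*_\Q s)+r^k\;\ge\;(r*_\R s)+r^k .
\end{equation}
Thus no construction by signed intercalate matrices, and in particular none by multiplicative pairs in $\Z_2^n$-graded quasialgebras, can produce all real admissible triples.

The proof has two independent parts. The first is a construction. After a Hamming ball has been deleted from a Hurwitz-Radon identity, certain linear combinations of the deleted variables can be restored, with a rescaling, at no cost in squares. The second is a lower bound for all integer formulas in the same range. We show that such a formula is combinatorially a piece of a Hurwitz-Radon identity apart from very few columns, and then apply an isoperimetric inequality. The exceptional columns are fewer than the restored variables, and \eqref{eq:main} follows. The lower bound is precise enough to give exact values of $r*_\Z s$ as well, including values for the families of \cite{LMGO,HHZ}.

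The paper is organized as follows. Section \ref{sec:prelim} recalls intercalate matrices and the method of subtraction. The rational formulas are constructed in Section \ref{sec:rational}. Section \ref{sec:iso} contains the isoperimetric inequalities, and Section \ref{sec:integer} the lower bound for integer formulas. In Section \ref{sec:gap} we prove \eqref{eq:main} and the results on optimality.

Throughout, $n=\lceil r/2\rceil$. Since $\rho(2^j)\le 2j+2$, we have $\delta(r)\ge 2^{n-1}$. For a polynomial $P$ we put $\Delta P(n)=P(n+1)-P(n)$. We also put
\[ \beta_d(n)=\binom nd+\binom n{d-2}+\binom n{d-4}+\cdots, \]
so that $\Delta\beta_d=\beta_{d-1}$. A binomial coefficient with negative lower entry is zero.

\section{Intercalate Matrices and the Method of Subtraction}\label{sec:prelim}

This section collects standard facts, for which see \cite{Y1} and \cite[Chapter 13]{S}.

\subsection{Integer formulas}\label{subsec:intercalate}
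Let $A$, $B$, $K$ be sets of cardinalities $r$, $s$, $N$. Their elements are called \emph{rows}, \emph{columns} and \emph{colors}. A real formula of size $[r,s,N]$ amounts to a family of matrices $M_a:\R^B\to\R^K$, $a\in A$, such that
\begin{equation}\label{eq:Hurwitz}
M_a^TM_a=I,\qquad M_a^TM_{a'}=-M_{a'}^TM_a\quad(a\ne a').
\end{equation}
If the entries are integers, then $M_a$ sends each basis vector $b\in B$ to plus or minus a basis vector. We denote the latter by $ab\in K$ and call it the color of the cell $(a,b)$. By \eqref{eq:Hurwitz}, no color occurs twice in a row or in a column, and
\begin{equation}\label{eq:intercalate}
ab=a'b'\iff a'b=ab'.
\end{equation}
An array with these properties is an \emph{intercalate matrix}. We allow colors which do not occur.

Call an integer formula \emph{full} if $s=N$. Each row $a$ is then a bijection $B\to K$. Together with its inverse it defines an involution of $B\sqcup K$, again written $a$. These involutions commute by \eqref{eq:intercalate}, so $\Z_2^A$ acts on $B\sqcup K$. The \emph{graph} of the full formula is the bipartite graph joining $b$ to $ab$ by an edge labelled $a$. The matrices
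\begin{equation}\label{eq:Clifford}
\begin{pmatrix}0&M_a^T\\ M_a&0\end{pmatrix},\qquad a\in A,
\end{equation}
anticommute and have square $I$, so they make $\bbC^{B\sqcup K}$ a Clifford module.

\subsection{Subtracting a Hamming ball}
Give the exterior algebra $\Lambda=\bigoplus_j\Lambda^j$ of $\bbC^n$ the Hermitian inner product for which the standard monomials are orthonormal. For $x\in\bbC^n$ let $\iota_x$ be the adjoint of $w\mapsto x\wedge w$, and put $\Gamma_xw=x\wedge w+\iota_xw$. The operator $\Gamma_x$ is self-adjoint, it depends $\R$-linearly on $x$, and $\Gamma_x^2=|x|^2I$. Hence $|\Gamma_xw|=|x||w|$.

Use the monomials and their multiples by $\sqrt{-1}$ as real bases. Then $\Gamma$ is a full integer formula of size $[2n,2^n,2^n]$ from the even part of $\Lambda$ to the odd part, and vice versa. In particular $\delta(2n)$ divides $2^n$. For $1\le d\le n-2$, the operators $\Gamma_x$ map
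\[ W_d=\Lambda^{d+2}\oplus\Lambda^{d+4}\oplus\cdots\qquad\text{into}\qquad Z_d=\Lambda^{d+1}\oplus\Lambda^{d+3}\oplus\cdots . \]
Counting real dimensions, we obtain an integer formula of size
\begin{equation}\label{eq:ball}
[\,2n,\ 2^n-2\beta_d(n),\ 2^n-2\beta_{d-1}(n)\,].
\end{equation}
This is an instance of the method of subtraction of \cite{LMGO,HHZ}.

\section{A New Series of Rational Formulas}\label{sec:rational}

In this section we increase the second entry of \eqref{eq:ball} without changing the other two.

\subsection{Balanced subspaces}
A vector $w\in\Lambda^d$ was discarded above because $\iota_xw$ lies outside $Z_d$. We can do without this component if it always carries the same proportion of the norm.

\begin{defi}
A real subspace $F\subseteq\Lambda^d$ is \emph{balanced} if $|\iota_xw|^2=\frac dn|x|^2|w|^2$ for all $x\in\bbC^n$ and $w\in F$.
\end{defi}

\begin{lem}\label{lem:restore}
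If $F$ is balanced, then for $w\in W_d$ and $w'\in F$ the vector $\Gamma_xw+x\wedge w'$ lies in $Z_d$, and
\begin{equation}\label{eq:restore}
|\Gamma_xw+x\wedge w'|^2=|x|^2\Bigl(|w|^2+\bigl(1-\tfrac dn\bigr)|w'|^2\Bigr).
\end{equation}
Consequently, over $\R$ the second entry of \eqref{eq:ball} can be increased by $\dim_\R F$.
\end{lem}
\begin{proof}
We have $|x\wedge w'|^2=|x|^2|w'|^2-|\iota_xw'|^2=(1-\frac dn)|x|^2|w'|^2$. Moreover
\[ \langle\Gamma_xw,x\wedge w'\rangle=\langle w,\iota_x(x\wedge w')\rangle=0, \]
since $\iota_x(x\wedge w')\in\Lambda^d$. This gives \eqref{eq:restore}. The last assertion follows by rescaling $w'$.
\end{proof}

\begin{ex}
Let $n=6$ and $d=2$. Then \eqref{eq:ball} is $[12,32,52]$, which is listed among the best known triples in \cite{HHZ}. The complex multiples of $e_1\wedge e_2+e_3\wedge e_4+e_5\wedge e_6$ form a balanced real plane. Therefore $[12,34,52]$ is admissible over $\R$.
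\end{ex}

\subsection{Large balanced subspaces}
Each summand in the next construction is a version of the standard quantum code of minimum distance two, compare \cite{Rai}. Over $\R$ several such codes can be added together, provided that their labels satisfy the sign relations of Clifford generators.

\begin{lem}\label{lem:code}
Let $d$ be even, let $2^l$ divide $p$, and let $n=dp$. Then $\Lambda^d$ contains a balanced subspace of dimension $lp^{d-2}$. It has an orthogonal basis of vectors with coefficients $0,\pm1$ and squared norm $p$.
\end{lem}
\begin{proof}
Let $H=\Z_2^l\times\Z_{p/2^l}$, and index the basis of $\bbC^n$ as $e_{j,g}$ with $1\le j\le d$ and $g\in H$. Identify a real function $w$ on $H^d$ with the vector
\[ \sum w(g_1,\dots,g_d)\,e_{1,g_1}\wedge\cdots\wedge e_{d,g_d}. \]
For $1\le i\le l$ let $\alpha_i\in H$ generate the $i$-th factor $\Z_2$, and let $\chi_i(h)=(-1)^{h_1+\cdots+h_{i-1}}$. Then
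\begin{equation}\label{eq:signs}
(\chi_i\chi_{i'})(\alpha_i+\alpha_{i'})=-1\qquad(i\ne i').
\end{equation}
Let $F_i$ consist of the real functions which are supported on $g_1-g_2+\cdots+g_{d-1}-g_d=\alpha_i$ and satisfy
\[ w(g_1+h,\dots,g_d+h)=\chi_i(h)\,w(g_1,\dots,g_d)\qquad(h\in H). \]
The permitted support is a union of $p^{d-2}$ orbits of size $p$ under diagonal translation, and each orbit gives one basis vector. The supports for different $i$ are disjoint. It remains to show that $F_1\oplus\cdots\oplus F_l$ is balanced.

Let $w=\sum w_i$ with $w_i\in F_i$. Fix $j$ and define the $p\times p$ matrices
\[ R_{ii'}(g,g')=\sum w_i(\dots,g,\dots)\,w_{i'}(\dots,g',\dots), \]
where $g,g'$ occupy position $j$ and the sum is over common values of the other coordinates. This entry vanishes unless $g'=g+\alpha_i+\alpha_{i'}$, and
\[ R_{ii'}(g+h,g'+h)=(\chi_i\chi_{i'})(h)\,R_{ii'}(g,g'). \]
So $R_{ii}$ is a scalar matrix. For $i\neq i'$, taking $h=\alpha_i+\alpha_{i'}$ and using \eqref{eq:signs} shows that $R_{ii'}$ is skew-symmetric, so it cancels $R_{i'i}=R_{ii'}^T$. Thus $\sum_{i,i'}R_{ii'}$ is scalar. Its trace is $|w|^2$, so it equals $p^{-1}|w|^2I$.

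It follows that the part of $\iota_xw$ obtained by contracting the $j$-th factor has squared norm $p^{-1}|w|^2\sum_g|x_{j,g}|^2$. The parts for different $j$ involve different monomials. Adding them gives $|\iota_xw|^2=p^{-1}|x|^2|w|^2$, and $p^{-1}=d/n$.
\end{proof}

\begin{thm}\label{thm:rational}
Let $d\ge4$ be even, let $l\ge1$, and let $n$ be a positive multiple of $2^ld$. Then
\[ \Bigl[\,2n,\ \ 2^n-2\beta_d(n)+l\,(n/d)^{d-2},\ \ 2^n-2\beta_{d-1}(n)\,\Bigr] \]
is admissible over $\Q$.
\end{thm}
\begin{proof}
Put $p=n/d$, and let $y_\nu$ be the coordinates of $w'$ in the basis of Lemma \ref{lem:code}. The left side of \eqref{eq:restore} is a sum of $2^n-2\beta_{d-1}(n)$ squares of integer bilinear forms. On the right side,
\[ \bigl(1-\tfrac dn\bigr)|w'|^2=(p-1)\sum y_\nu^2 . \]
The number $lp^{d-2}$ of these variables is divisible by $4$, and $p-1$ is a nonzero sum of four integer squares. By the four-square identity, an invertible rational substitution in each group of four variables turns $(p-1)\sum y_\nu^2$ into the sum of the squares of the new variables.
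\end{proof}

\section{Isoperimetric Inequalities}\label{sec:iso}

We need two facts about small sets in the graph of a full formula. One gives the size of a neighbourhood up to an additive constant. The other says that few vertices have many neighbours in a small set.

\subsection{Expansion in Clifford modules}
Let $V$ be a nondegenerate complex quadratic space of dimension $2n-1$. For a subspace $U$ of a finite-dimensional module over its Clifford algebra, let $VU$ be the span of all products $xw$ with $x\in V$, $w\in U$. Define $h_n(u)$ as the minimum of $\dim VU$ over all modules and all $U$ with $\dim U\ge u$. This function is nondecreasing in $u$. For $u\ge0$ the minimum is attained with $\dim U=u$, and $h_1(u)=u$.

By \eqref{eq:Clifford}, in the graph of a full formula with $r$ rows, any $u$ colors have at least $h_n(u)$ neighbours. The estimates below are thus linear relatives of Harper's theorem \cite{Har}. The use of a generic linear form is modelled on Green's proof of Macaulay's theorem \cite{G}.

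\begin{lem}\label{lem:generic}
For $n\ge2$ and $u\ge0$ there is an integer $0\le v\le u$ such that
\[ h_n(u)\ge v+h_{n-1}(v)\qquad\text{and}\qquad v\ge h_{n-1}(u-v). \]
In particular $h_n(1)\ge n$.
\end{lem}
\begin{proof}
Take $U$ with $\dim U=u$ and $\dim VU=h_n(u)$. Choose a nonzero isotropic $\psi\in V$ for which $v=\dim\psi U$ is maximal. Choose an isotropic $\psi^*$ with $\psi\psi^*+\psi^*\psi=1$, and let $V'$ be the orthogonal complement of $\psi$ and $\psi^*$. It is nondegenerate of dimension $2n-3$.

The kernel of $\psi$ on $VU$ contains $\psi U$, and the image contains $\psi V'U=V'\psi U$. This proves the first inequality.

Let $U_0=U\cap\ker\psi$, and take $w\in U_0$ and $x\in V'$. The square $x^2$ is a scalar $\lambda$, and $\psi_\tau=\psi+\tau x-\tau^2\lambda\psi^*$ is isotropic for all $\tau$. Choose $w_1,\dots,w_v\in U$ whose images form a basis of $\psi U$. By maximality, the vectors $\psi_\tau w_1,\dots,\psi_\tau w_v,\tau^{-1}\psi_\tau w$ are dependent for $\tau\ne0$. Letting $\tau\to0$ gives $xw\in\psi U$. So $V'U_0\subseteq\psi U$, which proves the second inequality.

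For $u=1$ the second inequality forces $v=1$, and $h_n(1)\ge n$ follows by induction.
\end{proof}

\begin{prop}\label{prop:expansion}
For every $L\ge0$ there is $c_L>0$ with the following property. If $P$ is an integer-valued polynomial which is constant or has positive leading coefficient, then there is $C=C(P,L)$ such that
\[ h_n\bigl(\Delta P(n)+z\bigr)\ge P(n)+c_L\,nz-C \]
for all $n\ge1$ and all integers $0\le z\le n^L$.
\end{prop}
\begin{proof}
Put $Q=\Delta P$. In each step it suffices to treat large $n$.

\emph{The case $z=0$.} We use induction on $\deg P$, constant polynomials being trivial. Apply Lemma \ref{lem:generic} with $u=Q(n)$. We claim that $v\ge Q(n-1)$ for large $n$. Otherwise $u-v\ge\Delta Q(n-1)+1$, and hence
\[ v\ge h_{n-1}\bigl(\Delta Q(n-1)+1\bigr). \]
If $\deg P=1$, the right side is at least $n-1$. If $\deg P\ge2$, it is at least $Q(n-1)+n-O(1)$, by the induction hypothesis for the polynomial $Q(n)+n$. Either bound contradicts $v<Q(n-1)$. Therefore
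\[ h_n(Q(n))\ge Q(n-1)+h_{n-1}(Q(n-1)) \]
for large $n$. Since $Q(n-1)=P(n)-P(n-1)$, summation finishes this case.

\emph{The general case.} We may take $2L$ to be an integer and use induction on it. For $L=0$, the first case applied to $P(n)$ and $P(n)+n$ gives $c_0=1$. Let $L\ge\frac12$ and $c=c_{L-1/2}$. For integers $n/2<j\le n$ and $0\le w\le n^L$, apply Lemma \ref{lem:generic} to $h_j(Q(j)+w)$, and write $v=Q(j-1)+w-\kappa$.

Suppose $\kappa\ge1$ and put $\kappa_0=\min\{\kappa,\lfloor(j-1)^{L-1/2}\rfloor\}\ge 1$. The induction hypothesis for $Q$ gives
\[ Q(j-1)+w\ge v\ge h_{j-1}\bigl(\Delta Q(j-1)+\kappa_0\bigr)\ge Q(j-1)+c(j-1)\kappa_0-O(1). \]
For large $n$ this yields $\kappa_0\le 4w/(cn)$. That is less than $\lfloor(j-1)^{L-1/2}\rfloor$, so $\kappa=\kappa_0$.

Thus, whatever the sign of $\kappa$, there is an integer $w'$ with $(1-\frac4{cn})w\le w'\le w$ and
\[ h_j(Q(j)+w)\ge Q(j-1)+w'+h_{j-1}(Q(j-1)+w'). \]
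Start from $j=n$, $w=z$, and iterate until the index is $\lfloor n/2\rfloor$. There are at least $n/2$ steps, and for large $n$ every $w'$ is at least $e^{-8/c}z$. Estimate the remaining term by the case $z=0$. We obtain the assertion with $c_L=\frac12e^{-8/c}$, which does not depend on $P$.
\end{proof}

\subsection{Vertices with many neighbours}
The components of the graph of a full formula are known to be quotients of cubes by doubly even codes \cite{DFG}. We need only the following consequence of the Hurwitz-Radon theorem.

\begin{lem}\label{lem:sparse}
Given an integer $L\ge1$ and $\eps>0$, there is $C$ such that the following holds for large $r$. If $T$ is a set of at most $n^L$ vertices on one side of the graph of a full formula with $r$ rows, then at most $C|T|/n$ vertices have $\eps n$ or more neighbours in $T$.
\end{lem}
\begin{proof}
Let $T'$ be the set of these vertices. On each component of the graph, $\Z_2^A$ acts through a quotient which acts freely and transitively. We regard the rows as vectors in this quotient. If $j$ rows span a subspace of dimension $i$, then an orbit of that subspace carries a formula of size $[j,2^{i-1},2^{i-1}]$. Hence $j\le\rho(2^{i-1})\le2i$.

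In each component, list the rows in decreasing order of the number of edges between $T$ and $T'$ which they label. Select a linearly independent set greedily from this list. It contains at least half of every initial segment, so it labels at least half of these edges. Keep only the selected edges. We obtain a subgraph of a disjoint union of cubes, with at least $\eps n|T'|/2$ edges.

Put $k=L+1$ and suppose that $|T'|>8k|T|/(\eps n)$. Repeatedly delete vertices of $T'$ of degree at most $\eps n/4$ and vertices of $T$ of degree at most $2k$. This removes at most $\eps n|T'|/4+2k|T|<\eps n|T'|/2$ edges, so some edges survive.

From a surviving vertex of $T$ there start at least $(\eps n/4-2k)^k$ walks of length $2k$ with distinct labels. They all end in $T$. In a cube the endpoint of such a walk determines its set of labels. So $|T|\ge(\eps n/4-2k)^k/(2k)!$, which exceeds $n^L$ for large $n$. Hence $C=8k/\eps$ will do.
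\end{proof}

\section{Integer Formulas near the Hurwitz-Radon Triples}\label{sec:integer}

Here we bound the size of an arbitrary integer formula by comparing it with a full one. No group grading is assumed.

\subsection{Charts}
Consider an integer formula with rows, columns and colors $A,B,K$, and a full formula with rows, columns and colors $A,\widehat B,\widehat K$.

\begin{defi}
A \emph{chart} is a subset $X\subseteq B$ with an injection $\vp:X\to\widehat B$ such that
\[ ax=a'x'\iff a\vp(x)=a'\vp(x')\qquad(a,a'\in A,\ x,x'\in X). \]
\end{defi}

Write $AX$ for the set of colors in the columns of $X$. A chart induces an injection $\vp:AX\to\widehat K$ by $\vp(ax)=a\vp(x)$. Suppose the two formulas have sizes $[r,D-t,D-u]$ and $[r,D,D]$. Every neighbour of $\widehat K\setminus\vp(AX)$ lies in $\widehat B\setminus\vp(X)$, and therefore
\begin{equation}\label{eq:chart}
h_n\bigl(u+|K\setminus AX|\bigr)\le t+|B\setminus X|.
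\end{equation}
Our task is to find a chart which omits very few columns, apart from those paid for by omitted colors.

\subsection{A first chart}
We use the following case of a theorem of Becker and Chapman \cite[Theorem 1.2]{BC}.

\begin{prop}\label{prop:BC}
There is an absolute constant $C$ with the following property. Let $G$ be a finite group, $\Omega$ a finite set and $\sigma:G\to\operatorname{Sym}(\Omega)$ a map. Suppose that for all $g,g'\in G$ the permutations $\sigma(g)\sigma(g')$ and $\sigma(gg')$ differ in at most $\eta$ points. Then $G$ acts on a set $\widehat\Omega\supseteq\Omega$ with $|\widehat\Omega\setminus\Omega|\le C\eta$ in such a way that each $g$ agrees with $\sigma(g)$ on all but at most $C\eta$ points of $\Omega$.
\end{prop}

\begin{lem}\label{lem:first}
Let an integer formula of size $[r,s,s+e]$ be given, with $r\ge2$. Then there are a full formula of size $[r,D,D]$, possibly with $D=0$, and a chart $X$ such that
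\[ |D-s|=O(r^2e),\qquad |B\setminus X|=O(r^3e). \]
The implied constants are absolute.
\end{lem}
\begin{proof}
Let $A=\{1,\dots,r\}$ and $J_a=M_1^TM_a$. The vector $J_ab$ is a signed basis vector if the color $ab$ occurs in row $1$, and is zero otherwise. The second alternative holds for at most $e$ columns $b$. For $a\ge2$ the matrix $J_a$ is skew-symmetric, so its zero rows and zero columns have the same indices. Put $1$ in the corresponding diagonal places. This gives a permutation $\widetilde J_a$ of $\Omega=\{\pm b\mid b\in B\}$.

If $J_{a'}b\ne0$, then $M_1J_{a'}b=M_{a'}b$, and so $J_aJ_{a'}b=-M_a^TM_{a'}b$ for $a\ge2$. By \eqref{eq:Hurwitz}, each of the relations
\[ \widetilde J_a^{\,2}=-1,\qquad \widetilde J_a\widetilde J_{a'}=-\widetilde J_{a'}\widetilde J_a\qquad(a,a'\ge2,\ a\ne a') \]
holds outside $O(e)$ points of $\Omega$.

Let $G$ be the group of order $2^r$ generated by a central involution $-1$ and elements $g_2,\dots,g_r$ which satisfy these relations exactly. For $a_1<\cdots<a_j$ define
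\[ \sigma(\pm g_{a_1}\cdots g_{a_j})=\pm\widetilde J_{a_1}\cdots\widetilde J_{a_j}. \]
A product of two ordered words is put in order by $O(r^2)$ uses of the relations. So Proposition \ref{prop:BC} applies with $\eta=O(r^2e)$.

The points of $\widehat\Omega$ fixed by $-1$ form an invariant set of size $O(r^2e)$, which we discard. The rest consists of $D$ orbits of $-1$ of size two, with $|D-s|=O(r^2e)$. Regard each such pair as a basis vector and its negative. Then $g_2,\dots,g_r$ act by anticommuting signed permutation matrices with square $-I$. These are skew-symmetric, and together with $g_1=I$ they form a full formula.

Call $b\in B$ \emph{sound} if $\{b,-b\}$ is one of the $D$ pairs. Let $X$ consist of the sound $b$ such that, for every $a\ge2$, the vector $J_ab$ is nonzero, equals $g_ab$, and is plus or minus a sound column. Then $|B\setminus X|=O(r^3e)$. For $x,x'\in X$ we have $ax=a'x'$ exactly when $J_ax=\pm J_{a'}x'$, that is, exactly when $g_ax$ and $g_{a'}x'$ belong to the same pair. So $x\mapsto\{x,-x\}$ is a chart.
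\end{proof}

\subsection{Improving the chart}
The next proposition reduces the loss from a multiple of $r^3t$ to a multiple of $t/n^2$.

\begin{prop}\label{prop:improve}
Given an integer $L\ge1$ and $\eps>0$, there is $C$ such that the following holds for large $r$. If $D$ is a multiple of $\delta(r)$, if $0\le u\le t\le n^L$, and if $[r,D-t,D-u]$ is admissible over $\Z$, then
\[ h_n(u+z)\le t+3\eps nz+Ct/n^2 \]
for some integer $0\le z\le t$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:first} with $e=t-u$. The number of columns of the resulting full formula is a multiple of $\delta(r)$ within $O(r^2t)$ of $D$. For large $r$ it therefore equals $D$. Choose a chart $(X,\vp)$ into this full formula with $|X|$ maximal, and put $T=\widehat B\setminus\vp(X)$. Then $|T|\le n^{L+4}$ for large $r$.

Call a color in $K$ \emph{heavy} if it occurs in more than $r/2$ columns of $X$, and \emph{light} otherwise. Define heavy and light colors in $\widehat K$ in the same way, using $\vp(X)$. Then $\vp$ is a bijection between the two sets of heavy colors.

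Let $E$ be the set of light colors in $\widehat K$. The number of light colors in $K$ is $|E|-u\le|E|$. Let $Y$ be the set of columns in $\widehat B$ which contain at least $\eps n$ light colors. Every color of $E$ has at least $r/2$ neighbours in $T$. Two applications of Lemma \ref{lem:sparse} give
\begin{equation}\label{eq:EY}
|E|\le C_1|T|/n,\qquad |Y|\le C_2|T|/n^2,
\end{equation}
where $C_1$ depends only on $L$, and $C_2$ on $L$ and $\eps$. Decreasing $\eps$ strengthens the conclusion, so we may assume $\eps\le1/(12C_1)$.

\medskip
\emph{Step 1: locating the columns.} Let $B'\subseteq B$ be the set of columns containing a heavy color. We claim that there is an injection $\vp':B'\to\widehat B$ such that, for all $a\in A$ and $b\in B'$,
\begin{equation}\label{eq:locate}
\text{$ab$ is heavy if and only if $a\vp'(b)$ is heavy, and in that case $\vp(ab)=a\vp'(b)$.}
\end{equation}
Suppose that $ab$ is heavy, and put $\widehat b=a\vp(ab)$. Whenever $ab=a'x$ with $x\in X$, we have $a'b=ax\in AX$ and
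\[ \vp(a'b)=a\vp(x)=aa'\vp(ab)=a'\widehat b. \]
So the set $R$ of rows $a'$ with $a'b\in AX$ and $\vp(a'b)=a'\widehat b$ has more than $r/2$ elements. Two such sets must meet. Hence $\widehat b$ does not depend on the choice of the heavy color in column $b$, and we set $\vp'(b)=\widehat b$.

Conversely, suppose that $a''\widehat b$ is heavy. Then $a''\widehat b=a'\vp(x)$ for some $a'\in R$ and $x\in X$. Thus $\vp(a''x)=a'\widehat b=\vp(a'b)$, so $a''x=a'b$. By \eqref{eq:intercalate} we get $a''b=a'x$, which is heavy. This proves \eqref{eq:locate}. It follows that two columns with the same image have the same color in some row, so $\vp'$ is injective.

For $b,b'\in B'$ we deduce that
\begin{equation}\label{eq:test}
ab=a'b'\iff a\vp'(b)=a'\vp'(b'),\qquad\text{provided that $ab$ or $a'b$ is heavy.}
\end{equation}
If $ab$ is heavy, this follows directly from \eqref{eq:locate}. If $a'b$ is heavy, first apply \eqref{eq:intercalate} to both equalities.

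\medskip
\emph{Step 2: a new chart.} Begin with the columns $b\in B'$ for which $\vp'(b)\notin Y$. By \eqref{eq:locate}, each of them contains fewer than $\eps n$ light colors. As long as some light color occurs in at least one but at most $2\eps n$ of the remaining columns, delete all columns containing it. Let $X'$ be the set left at the end.

We show that $(X',\vp')$ is a chart. Take $b,b'\in X'$ and $a,a'\in A$. By \eqref{eq:test} we may assume that $ab$ is light. This color occurs in more than $2\eps n$ cells $(a'',b'')$ with $b''\in X'$, and these lie in distinct rows. Choose such a cell for which both $a''b$ and $a''b'$ are heavy. By \eqref{eq:test} we have $a\vp'(b)=a''\vp'(b'')$, and also
\[ a'b'=a''b''\iff a'\vp'(b')=a''\vp'(b''). \]
Since $a''b''=ab$, this is the required equivalence.

\medskip
\emph{Step 3: counting the omitted columns.} Let $z$ be the number of light colors in $K\setminus AX'$, so that $z\le|E|$. At most $|Y|$ columns of $B'$ were excluded at the start of Step 2. Each deletion eliminated a light color and cost at most $2\eps n$ columns. Hence $|B'\setminus X'|\le|Y|+2\eps nz$.

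To count $B\setminus B'$, fix a row $a$. The colors $ab$ with $b\notin B'$ are distinct and light, and at most $z$ of them lie outside $AX'$. Suppose that $ab\in AX'$, and let $\widehat c\in\widehat K$ be its image under the new chart. There are more than $2\eps n$ cells $(a',x)$ with $x\in X'$ and $a'x=ab$. For each of them $ax=a'b$ is light, because $b\notin B'$. By \eqref{eq:locate}, the color
\[ a\vp'(x)=a'(a\widehat c\,) \]
is light as well. Thus $a\widehat c\in Y$. Since $b\mapsto a\widehat c$ is injective, $|B\setminus B'|\le z+|Y|$. Altogether, for large $r$,
\begin{equation}\label{eq:omitted}
|B\setminus X'|\le2|Y|+3\eps nz.
\end{equation}

\emph{Step 4: conclusion.} The maximality of $X$, together with \eqref{eq:EY} and \eqref{eq:omitted}, gives
\[ |T|\le t+|B\setminus X'|\le t+\bigl(2C_2/n^2+3\eps C_1\bigr)|T|\le t+\tfrac12|T| \]
for large $r$. So $|T|\le2t$. Hence $|Y|\le2C_2t/n^2$ and $z\le 2C_1t/n\le t$. Finally apply \eqref{eq:chart} to $X'$ and use \eqref{eq:omitted}. This proves the proposition with $C=4C_2$.
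\end{proof}

\subsection{The lower bound}
We can now state how many squares an integer formula may save.

\begin{thm}\label{thm:integer}
For every $d\ge1$ there is a constant $C_d$ with the following property. Let $P$ be an integer-valued polynomial of degree $d$ with positive leading coefficient, and let $r$ be sufficiently large in terms of $P$. If $D$ is a multiple of $\delta(r)$, if $0\le t<D$, and if
\[ t+C_d\,t/n^2\le P(n), \]
then
\[ r*_\Z(D-t)\ge D-\Delta P(n). \]
\end{thm}
\begin{proof}
Put $L=d+1$, and let $C_d$ be the constant of Proposition \ref{prop:improve} for $\eps=c_L/3$. Suppose that $[r,D-t,D-u]$ is admissible over $\Z$ with $u\ge\Delta P(n)+1$. For large $r$ we have $0\le u\le t\le P(n)<n^L$. Take $z$ from Proposition \ref{prop:improve}. Then $z+1\le n^L$, and Proposition \ref{prop:expansion} gives
\[ P(n)+c_Ln(z+1)-C(P,L)\le h_n(u+z)\le P(n)+c_Lnz. \]
This is impossible once $c_Ln>C(P,L)$.
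\end{proof}

\section{The Gap between Integer and Rational Formulas}\label{sec:gap}

\subsection{The main theorem}
For the triples \eqref{eq:ball}, the error term in Theorem \ref{thm:integer} is at most a fixed multiple of $n^{d-2}$. The gain in Theorem \ref{thm:rational} is an arbitrarily large multiple of the same power.

\begin{thm}\label{thm:gap}
For every integer $k\ge0$ there is a positive integer $q$ such that, for every positive multiple $r$ of $q$, some $s<2^{r/2}$ satisfies
\[ r*_\Z s>(r*_\Q s)+r^k. \]
In particular, infinitely many triples are admissible over $\Q$, and hence over $\R$, but not over $\Z$.
\end{thm}
\begin{proof}
Choose an even $d\ge k+4$, and then an integer $l\ge(C_d+1)d^{d-2}$. Let $r=2n$, where $n$ is a large multiple of $2^ld$. Put
\[ t=2\beta_d(n)-l\,(n/d)^{d-2},\qquad s=2^n-t. \]
By Theorem \ref{thm:rational},
\[ r*_\Q s\le2^n-2\beta_{d-1}(n). \]
For large $n$ we have $0<t\le n^d$, and so
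\[ t+C_d\,t/n^2\le2\beta_d(n)-n^{d-2}\le P(n),\qquad\text{where } P(n)=2\beta_d(n)-\binom n{d-2}. \]
Since $\delta(r)$ divides $2^n$, Theorem \ref{thm:integer} gives
\[ r*_\Z s\ge2^n-2\beta_{d-1}(n)+\binom n{d-3}. \]
As $d-3>k$, we have $\binom n{d-3}>r^k$ for large $n$. Any sufficiently large multiple $q$ of $2^{l+1}d$ therefore has the required property.
\end{proof}

\subsection{Optimality over the integers}
Theorem \ref{thm:integer} also measures how good the method of subtraction is among integer formulas. We first recall the triples of \cite{LMGO}, in the form given in \cite[Section 5]{HHZ}. Fix $1\le l<k$, let $\nu$ be large, and put $r=\rho(2^\nu)$. There is an integer formula of size $[r,2^\nu-t,2^\nu-u]$ with
\begin{equation}\label{eq:LMGO}
u=2\left(\binom{k-1}2+l+1\right),\qquad t=un-4\binom k3-2kl.
\end{equation}

\begin{cor}\label{cor:optimal}
\leavevmode
\begin{enumerate}
\item For fixed $k,l$ and all large $\nu$, the triples given by \eqref{eq:LMGO} satisfy
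\[ r*_\Z(2^\nu-t)=2^\nu-u. \]
\item For all large $n$,
\[ (2n)*_\Z(2^n-n^2+n-2)=2^n-2n. \]
\item For fixed $d\ge3$,
\[ (2n)*_\Z\bigl(2^n-2\beta_d(n)\bigr)=2^n-2\beta_{d-1}(n)+O(n^{d-3}). \]
\end{enumerate}
\end{cor}
\begin{proof}
The upper bounds are \eqref{eq:LMGO} and \eqref{eq:ball}, with $d=2$ in (2). For the lower bound in (1), apply Theorem \ref{thm:integer} with $P(n)=un$. For (2) and (3), apply it with $P(n)=2\beta_d(n)+C\binom n{d-2}$, where $C$ is a sufficiently large integer depending on $d$. Then $\Delta P(n)=2\beta_{d-1}(n)+C\binom n{d-3}$, and the last term vanishes for $d=2$.
\end{proof}

\begin{rem}
Corollary \ref{cor:optimal} concerns the third entry, and only integer formulas. We have not determined the corresponding real values, nor the least $r$ for which the integer and real problems differ. In Theorem \ref{thm:gap} the number $s$ is exponential in $r$, so the gap we obtain is small compared with $s$. Our method does not decide whether the ratio $(r*_\Z s)/(r*_\R s)$ is bounded.
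\end{rem}

\end{document}
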